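# High-contrast random systems of PDEs: Anderson localisation throughout the gaps of the homogenised operator

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the operator of linear elasticity in $\mathbb R^d$, $d\ge2$, with independent soft inclusions of size $\varepsilon$ in the double-porosity regime. Its spectrum is known to invade the gaps of the two-scale limit operator, and it may fill them completely. We prove that this additional spectrum is localised. On any compact subinterval of a gap, and for all small $\varepsilon$, the spectrum is pure point, the eigenfunctions decay exponentially at a rate independent of $\varepsilon$, and strong dynamical localisation holds. The coefficients are discontinuous, and their law needs no regularity. We ask only that it allow two comparable inclusions with equally many resonances below the gap, so it may be supported on two points. The proof does not use a Wegner estimate.

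**2020 MSC classes:** primary 47B80, 35B27; secondary 35P05, 74Q15, 82B44.

## 1 Introduction

Soft inclusions of size $\varepsilon$ and stiffness $\varepsilon^2$, placed in a stiff matrix, resonate at frequencies of order one. For periodic arrangements the limit $\varepsilon\to0$ is described by a two-scale operator $\mathcal A^{\rm hom}$ [2]. Zhikov [22] showed that its spectrum has gaps, and that the spectra of the original operators $\mathcal A^\varepsilon$ converge to it. The composite therefore stops waves with frequencies in these gaps.

In a random medium the convergence of spectra fails. This was discovered by Cherdantsev, Cherednichenko and Velčić [9] for scalar operators, and extended to systems by Capoferri, Cherdantsev and Velčić [7]. Rare regions with atypical inclusions create spectrum inside the gaps of $\mathcal A^{\rm hom}$, and there are natural models with $\sigma(\mathcal A^\varepsilon)=[0,\infty)$ for every $\varepsilon$. The additional spectrum is negligible in any fixed bounded region as $\varepsilon\to0$ [9], and quantitative homogenisation is now available [4, 5]. These results do not describe a medium with fixed $\varepsilon$ over unlimited times and distances. They leave open whether a random composite still stops waves in the gaps predicted by homogenisation.

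Localisation of classical waves is known near the edges of true spectral gaps, for disorder with a density; see [12, 17], and [3] for capacitance operators of resonator crystals. In the double-porosity regime the closest result is due to Capoferri and Täufer [8]. They treat a scalar operator with spherical inclusions whose interfaces are smoothed so that the coefficients are Lipschitz. The radii have a bounded density that is thin near its endpoint, and localisation is obtained in some neighbourhood of a band edge of $\mathcal A^\varepsilon$. They identify quantitative unique continuation as the main obstacle to discontinuous coefficients and singular laws.

For Schrödinger operators, singular laws were treated by Bourgain and Kenig [6] and by Germinet and Klein [14]. On the lattice, all dimensions were recently covered by Li, Liu and Zhang [19]. These proofs need lower bounds for solutions at distance $r$ that are not much worse than $\exp(-r^{4/3})$. The bound available for the present equations is doubly exponential (Lemma 4.3).

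In this paper we show, under a non-degeneracy condition on the disorder, that *the gaps of $\mathcal A^{\rm hom}$ are mobility gaps of $\mathcal A^\varepsilon$*. The result covers systems, sharp interfaces and two-valued disorder. It holds on intervals that do not shrink with $\varepsilon$, and it does not require $\mathcal A^\varepsilon$ to have a gap.

The main idea is to count the solutions that decay away from an atypical region, instead of estimating the distance to the spectrum. This number can only decrease as the surrounding medium is revealed. It drops with definite probability whenever a decaying solution is much larger on some inclusion than it is further out. The criterion involves only a ratio of amplitudes, so doubly exponential unique continuation suffices. A separate argument then passes from one complex energy to all real energies, again without a Wegner estimate.

We use the multiscale method of Fröhlich and Spencer [13], the two-box idea of von Dreifus and Klein [11], and a Bernoulli decomposition in the spirit of [1, 6]. Starting from a large deviation bound for local averages follows Klopp [18]. Removing resonances by successively revealed distant sites has precedents on the lattice in the work of Imbrie [15] and of Liu, Shi and Zhang [20], where exponential lower bounds on solutions are available.

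### Structure of the paper

Section 2 describes the model and Section 3 states the theorem. Section 4 collects local estimates. Section 5 contains the multiscale analysis, whose core is Proposition 5.4. Section 6 completes the proof, and Section 7 gives examples.

## 2 Statement of the problem

### 2.1 Probabilistic and geometric setting

Let $d\ge2$, $Y=(-\frac12,\frac12)^d$ and $Y_z=Y+z$. Distances between points are measured in the maximum norm. Functions take values in $\mathbb C^d$, and $e(u)=\operatorname{sym}\nabla u$. All tensors are real and have the symmetries of elasticity. They are compared as quadratic forms on symmetric matrices.

A *cell type* is a pair $\mathsf s=(Q,\mathsf C_0)$, where $Q\subset Y$ is open, possibly empty, and $\mathsf C_0$ is a constant tensor. Types range over a standard Borel space on which $\mathsf C_0$ and $(\mathsf s,y)\mapsto1_Q(y)$ are measurable. The cells $Y_z$, $z\in\mathbb Z^d$, carry independent types $\mathsf s_z=(Q_z,\mathsf C_{0,z})$ with common law $\mu$.

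**Assumption 2.1.** There are $\tau,C>0$ such that every type satisfies the following.

(a) $\operatorname{dist}(Q,\partial Y)\ge\tau$ and $C^{-1}\le\mathsf C_0\le C$.

(b) For each $u\in H^1(Y)$ there is $v\in H^1_0(Q)$ with $\|e(u-v)\|_{L^2(Y)}\le C\|e(u)\|_{L^2(Y\setminus Q)}$.

Part (b) is the usual extension property. It holds for a Lipschitz shape with connected complement, and uniformly under the geometric hypotheses of [7, §2]; see also [21].

### 2.2 The mathematical model

Fix a constant tensor $\mathsf C_1>0$. Let $\mathsf C^\varepsilon=\varepsilon^2\mathsf C_{0,z}$ on $\varepsilon(Q_z+z)$, and $\mathsf C^\varepsilon=\mathsf C_1$ outside the inclusions. We denote by $\mathcal A^\varepsilon$ the self-adjoint operator in $L^2(\mathbb R^d)$ given by the form
$$\int_{\mathbb R^d}\mathsf C^\varepsilon e(u)\cdot\overline{e(v)},\qquad u,v\in H^1(\mathbb R^d).$$

Let $\mathcal A_0^{\mathsf s}$ be the Dirichlet operator $-\operatorname{div}\mathsf C_0e(\cdot)$ in $Q$. Let $\sigma(\mathcal A_0)$ be the smallest closed set that contains $\sigma(\mathcal A_0^{\mathsf s})$ for almost every $\mathsf s$; we discard the exceptional types. For $\lambda\notin\sigma(\mathcal A_0)$ define symmetric matrices by
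$$\xi\cdot\boldsymbol\beta_{\mathsf s}(\lambda)\xi=\lambda\,\xi\cdot\xi+\lambda^2\int_Q\xi\cdot(\mathcal A_0^{\mathsf s}-\lambda)^{-1}\xi,\qquad \boldsymbol\beta(\lambda)=\int\boldsymbol\beta_{\mathsf s}(\lambda)\,d\mu(\mathsf s).$$

**Definition 2.2.** A *gap* is a connected component of the open set $\{\lambda>0:\lambda\notin\sigma(\mathcal A_0),\ \boldsymbol\beta(\lambda)<0\}$.

In the setting of [7, §4] these are exactly the gaps of $\sigma(\mathcal A^{\rm hom})$. Only Definition 2.2 enters the proofs.

Fix a compact interval $I$ inside a gap. Let $N(\mathsf s)$ be the number of eigenvalues of $\mathcal A_0^{\mathsf s}$ below $I$, counted with multiplicity.

**Assumption 2.3.** There are $p\in(0,\frac12)$, a ball $B$, and a random pair of types $\mathsf s^\pm=(Q^\pm,\mathsf C_0^\pm)$ whose laws satisfy $p(\mu^-+\mu^+)\le\mu$, such that almost surely
$$Q^-\subset Q^+,\qquad \mathsf C_0^-\ge\mathsf C_0^+,\qquad N(\mathsf s^-)=N(\mathsf s^+).$$
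Moreover, one of the following holds.

(a) Almost surely $Q^-\subset K$ and $B\subset Q^+\setminus K$, where $K\subset Y$ is a fixed compact set with $Y\setminus K$ connected.

(b) Almost surely $B\subset Q^-$ and $\mathsf C_0^--\mathsf C_0^+\ge c$ for a fixed $c>0$.

In words, some inclusion can be made larger or softer without moving a resonance across the gap. The rest of the law is unrestricted.

### List of notation

| Symbol | Description |
|---|---|
| $H$, $h$, $G$ | Rescaled operator, its form and its resolvent, §4.1 |
| $\Lambda_L(x)$, $\partial E$ | Cube of sites, outer boundary of a set of sites, §4.1 |
| $\lvert u\rvert_z$, $w_z(u)$ | Norm on a cell, seminorm (4.2) |
| $L_k$, $R_k$ | Length scales, §5.1 |
| $\mathcal B_k$, $\mathcal B_k^*$, $D_k^t$ | Bad sites and sites far from them, Definition 5.1 |
| $X_r$, $a_r(u)$, $n_r$ | Neighbourhood of a defect, amplitude, number of decaying solutions, §5.2 |

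## 3 Main results

Write $1_x$ for multiplication by the characteristic function of $Y_x$.

**Theorem 3.1.** *Let $I$ be a compact interval inside a gap, and let Assumptions 2.1 and 2.3 hold. There are $\varepsilon_0,c>0$ and $\gamma=\gamma(d)>0$ such that the following holds for $0<\varepsilon<\varepsilon_0$.*

*(a) Almost surely, $\mathcal A^\varepsilon$ has only pure point spectrum in $I$. Its eigenvalues in $I$ have finite multiplicity, and each corresponding eigenfunction satisfies $\|1_xu\|\le C_ue^{-c|x|}$ for all $x\in\mathbb Z^d$.*

*(b) For all $x,y\in\mathbb Z^d$, with $r=\varepsilon^{-1}+|x-y|$,*
$$\mathbb P\Big(\sup_{|f|\le1_I}\|1_xf(\mathcal A^\varepsilon)1_y\|>e^{-cr}\Big)\le e^{-r^\gamma},\tag{3.1}$$
*where the supremum is over Borel functions.*

**Remark 3.2.**

(i) The choice $f(\lambda)=1_I(\lambda)\cos(t\sqrt\lambda)$ shows that elastic waves with squared frequencies in $I$ stay confined for all times. For initial data with bounded support, every spatial moment of this part of the wave is bounded in expectation, uniformly in $t$ and $\varepsilon$.

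(ii) In the setting of [7], two-scale resolvent convergence prevents $1_x1_I(\mathcal A^\varepsilon)1_x$ from tending to zero when the interior of $I$ meets $\sigma(\mathcal A^{\rm hom})$. Thus (3.1) cannot extend into the bands. We make no claim about the spectral type there.

(iii) The theorem and its proof apply to scalar operators, with $\nabla u$ in place of $e(u)$.

(iv) We do not know whether Assumption 2.3 can be removed. It excludes, for instance, a single shape of fixed stiffness that is either present or absent.

## 4 Local estimates

### 4.1 Conventions

We rescale space by $\varepsilon^{-1}$. Then $\mathcal A^\varepsilon$ becomes an operator $H$, with form $h$, whose coefficient $\mathsf C$ equals $\mathsf C_{0,z}$ on $Q_z+z$ and $\varepsilon^{-2}\mathsf C_1$ elsewhere.

Let $I_\delta$ be the closed $\delta$-neighbourhood of $I$, and choose $\delta>0$ so that $I_{2\delta}$ lies in the gap. Throughout,
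$$\operatorname{Re}\zeta\in I_\delta,\qquad|\operatorname{Im}\zeta|\le\varepsilon^3,\qquad L_0=\lceil\varepsilon^{-2}\rceil .$$
All statements are for sufficiently small $\varepsilon$. This threshold and the constants $c,C>0$ are independent of $\zeta$, of the configuration and of the scales introduced later. The constants are also independent of $\varepsilon$.

Put $\Lambda_L(x)=\{z\in\mathbb Z^d:|z-x|\le L\}$. Sites at distance one are adjacent. This defines paths, components, and the outer boundary $\partial E$ of a set $E\subset\mathbb Z^d$. We identify $E$ with the interior of the union of its closed cells, and write $|u|_z=\|u\|_{L^2(Y_z)}$.

A *solution in $E$* is a function $u\in H^1(E)$ with $h(u,v)=\zeta(u,v)$ for all $v\in H^1_0(E)$. We write $H_E$ for the Dirichlet operator in $E$, and put $G_E=(H_E-\zeta)^{-1}$ and $G=(H-\zeta)^{-1}$.

For a real Lipschitz cut-off $\chi$, testing the equation with $\chi^2u$ and using Korn's first inequality gives the Caccioppoli estimate
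$$c\|\nabla(\chi u)\|^2\le h(\chi u,\chi u)\le|\zeta|\,\|\chi u\|^2+C\varepsilon^{-2}\big\||\nabla\chi|\,u\big\|^2.\tag{4.1}$$

We realise the law $\mu$ as follows. Independently, each site is *active* with probability $2p$. An active site carries a pair $(\mathsf s^-,\mathsf s^+)$ from Assumption 2.3, and an independent fair *sign* which selects its type. An inactive site has a type with law $(\mu-p\mu^--p\mu^+)/(1-2p)$.

If $\mathsf C^\pm$ are the two possible coefficients at an active site $z$, then $\mathsf C^-\ge\mathsf C^+$. Put
$$T_zu=1_{Y_z}(\mathsf C^--\mathsf C^+)^{1/2}e(u),\qquad w_z(u)=\|T_zu\|\le C\varepsilon^{-1}\|u\|_{H^1(Y_z)}.\tag{4.2}$$
The two forms then satisfy $h^-(u,v)-h^+(u,v)=(T_zu,T_zv)$.

All $\sigma$-algebras are completed. Events that assert the existence of a solution with prescribed bounds are projections of Borel sets, and hence are measurable.

### 4.2 Typical cubes

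Let $\lambda^*=\max I_{2\delta}$, and choose $c_0>0$ with $\boldsymbol\beta(\lambda^*)\le-3c_0$. A *block* is a cube of $n^d$ sites, where $n=\lfloor c_1/\varepsilon\rfloor$ and $c_1$ is a small constant fixed below. A cube is *typical* if the average of $\boldsymbol\beta_{\mathsf s_z}(\lambda^*)$ over every block that meets it is at most $-2c_0$. By Hoeffding's inequality,
$$\mathbb P\big(\Lambda_L(x)\text{ is not typical}\big)\le CL^de^{-c\varepsilon^{-d}},\qquad L\ge L_0.\tag{4.3}$$

**Lemma 4.1.** *Let $\Lambda$ be a typical cube or a single cell. The following statements hold, and remain true after one sign in $\Lambda$ is reversed.*

*(a) The operator $H_\Lambda$ has no spectrum in $I_{2\delta}$, and exactly $\sum_{z\in\Lambda}N(\mathsf s_z)$ eigenvalues below it. Moreover, $\|G_\Lambda\|_{H^{-1}\to H^1_0}\le C$.*

*(b) If $\Lambda=\Lambda_L(x)$ with $L\ge L_0$, every solution in $\Lambda$ satisfies*
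$$\|u\|_{H^1(\Lambda_{L/2}(x))}\le e^{-c\varepsilon L}\max_{y\in\Lambda}|u|_y.$$

*Proof.* (a) Let $\lambda\in I_{2\delta}$. Let $V_0\subset H^1_0(\Lambda)$ be the sum of the spaces $H^1_0(Q_z+z)$. On $V_0$ the form $h-\lambda$ is non-degenerate, with negative index $\sum N(\mathsf s_z)$. It suffices to show that it is positive on the $(h-\lambda)$-orthogonal complement of $V_0$.

Let $\mathcal R$ act as $(\mathcal A_0^{\mathsf s_z}-\lambda)^{-1}$ on each inclusion and as zero elsewhere. The complement consists of the functions $u=\tilde u+\lambda\mathcal R\tilde u$, where $\tilde u\in H^1_0(\Lambda)$ is $h$-orthogonal to $V_0$. For these,
$$(h-\lambda)(u,u)=h(\tilde u,\tilde u)-(\mathcal M\tilde u,\tilde u),\qquad\mathcal M=\lambda+\lambda^2\mathcal R.$$
The function $\tilde u$ minimises the energy in each inclusion. Hence Assumption 2.1(b) and Korn's inequality give $h(\tilde u,\tilde u)\ge c\varepsilon^{-2}\|\nabla\tilde u\|^2$. The operator $\mathcal M$ is bounded and acts cell by cell. For a single cell, Poincaré's inequality finishes the proof.

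For a typical cube, extend $\tilde u$ by zero and tile space by blocks. The matrices $\boldsymbol\beta_{\mathsf s}$ increase on $I_{2\delta}$, because $\partial_\lambda\mathcal M=(1+\lambda\mathcal R)^2$. Their averages at $\lambda$ over blocks meeting $\Lambda$ are therefore at most $-c_0$, even after one reversal. On such a block write $\tilde u=\xi+v$, where $\xi$ is the mean value. With norms taken over the block,
$$(\mathcal M\tilde u,\tilde u)\le-c_0\|\xi\|^2+C\|\xi\|\|v\|+C\|v\|^2\le C\|v\|^2\le Cn^2\|\nabla\tilde u\|^2.$$
Positivity follows if $c_1$ is small.

By the spectral theorem, $G_\Lambda$ is uniformly bounded from the dual of the norm $\|v\|_h^2=h(v,v)+\|v\|^2$ to that norm. This implies the stated bound.

(b) We use the argument of Combes and Thomas [10]. Let $\chi$ be a cut-off in $\Lambda$ whose gradient is supported in $\Lambda_{L-1}(x)\setminus\Lambda_{L-2}(x)$. The functional $F=(h-\zeta)(\chi u,\cdot)$ is supported there too. By (4.1) its norm is at most $\varepsilon^{-C}\|u\|_{L^2(\Lambda)}$.

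Take a weight $\varphi$ with $|\nabla\varphi|\le c_2\varepsilon$, which vanishes on the support of $F$ and equals $c_2\varepsilon L/4$ on $\Lambda_{L/2}(x)$. The form $h(e^{-\varphi}v,e^\varphi v')$ differs from $h(v,v')$ by at most $Cc_2\|v\|_h\|v'\|_h$. For small $c_2$, a Neumann series gives $\|e^\varphi\chi u\|_h\le C\|F\|_{H^{-1}}$. Since $\varepsilon L\ge L^{1/2}$, the powers of $L$ and $\varepsilon^{-1}$ are absorbed by the exponential. ∎

Suppose that $\Lambda=\Lambda_{L_0}(x)$ is as in the lemma, and that $(h-\zeta)(\phi,\cdot)=F$ in $\Lambda$. Applying (b) to $\phi-G_\Lambda F$ gives
$$\|\phi-G_\Lambda F\|_{H^1(Y_x)}\le e^{-c/\varepsilon}\Big(\max_{y\in\Lambda}|\phi|_y+\|F\|_{H^{-1}}\Big).\tag{4.4}$$

The next lemma is where the condition $N(\mathsf s^-)=N(\mathsf s^+)$ is used.

**Lemma 4.2.** *Let $z$ be active and let $\Lambda=\Lambda_{L_0}(z)$ be typical. Put $K^\pm(\zeta)=T_zG_\Lambda^\pm T_z^*$, where $\pm$ is the sign at $z$. Then $\operatorname{Re}(1+K^+(\zeta))\ge c$.*

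*Proof.* Let $\lambda=\operatorname{Re}\zeta$. The Dirichlet eigenvalues of $(1-t)h^-+th^+$ are non-increasing in $t\in[0,1]$. By Lemma 4.1(a), the two endpoints have no eigenvalue at $\lambda$ and equally many below it. Hence $\lambda$ is not an eigenvalue for any $t$.

By the resolvent identity, $1-tK^-(\lambda)$ is invertible for all $t\in[0,1]$. Since $K^-(\lambda)$ is self-adjoint, $1-K^-(\lambda)>0$. Also $\|K^-(\lambda)\|\le C$, because $\|T_zv\|^2\le h^-(v,v)$. Thus
$$1+K^+(\lambda)=(1-K^-(\lambda))^{-1}\ge c.$$
Finally, (4.2) gives $\|K^+(\zeta)-K^+(\lambda)\|\le C\varepsilon^{-2}|\operatorname{Im}\zeta|\le C\varepsilon$. ∎

### 4.3 Estimates for arbitrary configurations

We need the classical propagation of smallness for real-analytic functions; see [16]. Let $U$ be a bounded connected open set, let $B'\subset U$ be a ball, and let $U'\Subset U$. There are $C$ and $\theta\in(0,1)$ such that every solution of $-\operatorname{div}\mathsf C_1e(u)=\zeta'u$ in $U$, with $|\zeta'|\le1$, satisfies
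$$\|u\|_{L^2(U')}\le C\|u\|_{L^2(B')}^\theta\|u\|_{L^2(U)}^{1-\theta}.\tag{4.5}$$
The constants are uniform in $\zeta'$, since the interior analyticity estimates for this constant-coefficient elliptic system are uniform.

**Lemma 4.3.** *(a) Let $z_0,\dots,z_n$ be a path. Suppose that, in each cube $\Lambda_1(z_i)$ with $i<n$, the function $u$ is a solution with cell norms at most $M$. Then*
$$\log\frac M{|u|_{z_n}}\le C^n\Big(\log\frac M{|u|_{z_0}}+\log\frac1\varepsilon\Big).$$

*(b) Let $z$ be active with sign $-$, and let $u$ be a solution in $\Lambda_1(z)$ with cell norms at most $M$. Then*
$$\log\frac M{w_z(u)}\le C\Big(\log\frac M{|u|_z}+\log\frac1\varepsilon\Big).$$

*Proof.* Let $\Gamma$ and $\Gamma'$ be the open $\tau$- and $\tau/2$-neighbourhoods of $\partial Y_z$. They are connected and meet no inclusion. Cut $u$ off within $\tau/4$ of $\partial Y_z$, and apply (4.1) and Lemma 4.1(a) for a single cell. This gives
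$$|u|_z\le\varepsilon^{-C}\|u\|_{L^2(\Gamma')}.\tag{4.6}$$
If $z'$ is adjacent to $z$, then $\Gamma\cap Y_{z'}$ contains a ball. So (4.5) yields $|u|_z\le\varepsilon^{-C}|u|_{z'}^\theta M^{1-\theta}$, and iteration proves (a).

For (b), take $z=0$ and $U=\Gamma\cup(Y\setminus K)$, with $K=\emptyset$ in case (b) of Assumption 2.3. In $U$, the function $u$ solves the constant-coefficient equation with $\zeta'=\varepsilon^2\zeta$ and source
$$v\mapsto\int_{Q^-\cap U}(\mathsf C_1-\varepsilon^2\mathsf C_0^-)e(u)\cdot\overline{e(v)}.$$
The source vanishes in case (a), and has $H^{-1}$-norm at most $Cw_0(u)$ in case (b). Hence $u=u_1+u_2$, where $u_1$ solves the homogeneous equation and $\|u_2\|_{H^1(U)}\le Cw_0(u)$.

In both cases $\|e(u_1)\|_{L^2(B)}\le Cw_0(u)$. Test the equation for $u_1$ with $\chi^2u_1$, where $\chi$ is a cut-off in $B$. Since $|\zeta|\ge c$, we obtain $\|u_1\|_{L^2(B')}\le C\varepsilon^{-2}w_0(u)$ on a smaller ball $B'$. Also $w_0(u)\le\varepsilon^{-C}M$ by (4.1). Now (4.5) and (4.6) give $|u|_0\le\varepsilon^{-C}w_0(u)^\theta M^{1-\theta}$. ∎

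**Lemma 4.4.** *Let $E$ be finite, and let $E'$ be the set of sites within distance one of $\partial E$. Let $u,u'$ be solutions in $E\cup E'$ for two forms $h,h'$ whose coefficients agree outside $E$. Then*
$$|\operatorname{Im}\zeta|\,\|u\|_{L^2(E)}^2\le\varepsilon^{-C}\|u\|^2_{L^2(E')},\qquad|(h-h')(u,u')|\le\varepsilon^{-C}\|u\|_{L^2(E')}\|u'\|_{L^2(E')}.$$

*Proof.* Let $\chi_E(y)=(1-\operatorname{dist}(y,\bigcup_{z\in E}Y_z))_+$. Its gradient is supported in the cells of $\partial E$. Subtract the identities $h(u,\chi_Eu')=\zeta(\chi_Eu,u')$ and $h'(\chi_Eu,u')=\bar\zeta(\chi_Eu,u')$. By (4.1),
$$\big|(h-h')(u,u')-2i\operatorname{Im}\zeta\,(\chi_Eu,u')\big|\le\varepsilon^{-C}\|u\|_{L^2(E')}\|u'\|_{L^2(E')}.$$
Taking $h'=h$ and $u'=u$ bounds $|\operatorname{Im}\zeta|(\chi_Eu,u)$, which proves the first claim. The same bound holds for $u'$, and the Cauchy–Schwarz inequality gives the second claim. ∎

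## 5 Multiscale analysis

### 5.1 Good and bad sites

Fix $\zeta$. Let $\alpha$ be a large even integer depending only on $d$, and put
$$R_k=L_k^\alpha,\qquad L_{k+1}=R_k^6,\qquad\Delta_k=3L_k^{d+2}R_k^5,\qquad g=\lceil(\log L_0)^{2/3}\rceil.$$
From now on $C$ may depend on $\alpha$. Constants denoted by $C_d$ depend on $d$ but not on $\alpha$.

**Definition 5.1.** We define sets $\mathcal B_k\subset\mathbb Z^d$ of bad sites recursively. Write $x\in\mathcal B_k^*$ if $x\in\mathcal B_k$, either in the given configuration or after reversing one sign. Put
$$D_k^t=\{x:\operatorname{dist}(x,\mathcal B_j^*)>R_j^t\text{ for all }j<k\},\qquad1\le t\le4,\quad0\le k\le\infty.$$
We declare $x\notin\mathcal B_0$ if $\Lambda_{L_0}(x)$ is typical and $\Lambda_g(x)$ contains an active site with sign $-$. We declare $x\notin\mathcal B_{k+1}$ if the following two conditions hold.

**(G1)** The cube $\Lambda_{2L_{k+1}}(x)$ contains at most $L_k^{d+2}$ sites of $\mathcal B_k^*$.

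**(G2)** Let $t\in\{2,4\}$, and let $y\in D_k^1\cap\Lambda_{L_{k+1}}(x)$ satisfy $R_k<\operatorname{dist}(y,\mathcal B_k^*)\le R_k^t$. Let $\mathcal C$ be the component of $\{\operatorname{dist}(\cdot,\mathcal B_k^*)\le R_k^{t+1}\}$ containing $y$. Then every solution in $\mathcal C$ satisfies
$$2|u|_y\le\max\{|u|_{y'}:y'\in\mathcal C\cap D_k^4,\ \operatorname{dist}(y',\mathcal B_k^*)>R_k^t\}.$$

The maximum of an empty set is zero. Condition (G2) says that solutions grow outwards once we are far enough from a defect. It imposes no bound inside the defect.

Under (G1), the $R_k^5$-neighbourhood of $\mathcal B_k^*$ in $\Lambda_{3L_{k+1}/2}(x)$ is covered by at most $L_k^{d+2}$ cubes, whose side lengths sum to at most $\Delta_k$. In particular, $\operatorname{diam}\mathcal C\le\Delta_k$.

By induction, the definitions are *local*. Whether $x\in\mathcal B_k$ or $x\in\mathcal B_k^*$ depends only on the sites in $\Lambda_{3L_k}(x)$. Whether $x\in D_k^t$ depends only on the sites in $\Lambda_{L_k}(x)$.

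**Theorem 5.2.** *For all $k\ge0$ and $x\in\mathbb Z^d$, we have $\mathbb P(x\in\mathcal B_{k+1})\le e^{-L_k}$.*

We first record the deterministic consequences of the definition.

**Lemma 5.3.** *Let $x\notin\mathcal B_k$.*

*(a) If $x\notin D_k^4$, its component in $\mathbb Z^d\setminus D_k^4$ is contained in $\Lambda_{L_k/4}(x)$.*

*(b) If $x\in D_k^1$, every solution in $\Lambda_{L_k}(x)$ satisfies*
$$|u|_x\le e^{-c\varepsilon L_k}\max\{|u|_y:y\in D_k^4\cap\Lambda_{L_k}(x)\}.$$

*(c) Let the sites of $Z\subset D_k^3$ have mutual distances greater than $2L_0$, and let $h'$ be obtained by reversing some signs on $Z$. Suppose that $(h'-\zeta)(\phi,\cdot)=\sum_{z\in Z}F_z$ in $\Lambda_{L_k}(x)$, where $|F_z(v)|\le s\|v\|_{H^1(Y_z)}$. If $x\in D_k^1$, then*
$$|\phi|_x\le Cs+\tfrac12\sup\{|\phi|_y:y\in D_k^1\cap\Lambda_{L_k}(x)\}.$$
*This also holds for $k=\infty$, with $L_\infty=\infty$ and $\mathcal B_\infty=\emptyset$, provided $\operatorname{dist}(x,\mathcal B_j^*)>R_j^2$ for all large $j$.*

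*Proof.* (a) The statement is empty for $k=0$. Suppose that a path outside $D_{k+1}^4$ starts at $x\notin\mathcal B_{k+1}$ and leaves $\Lambda_{L_{k+1}/4}(x)$. By the covering above, it crosses an annulus about $x$ of width $L_k$ that avoids the $R_k^4$-neighbourhood of $\mathcal B_k^*$. The crossing lies outside $D_k^4$ and outside $\mathcal B_k$. This contradicts the statement for $k$.

(b) We prove the estimate with a rate $m_k$ in place of $c\varepsilon$. Lemma 4.1(b) gives $m_0=c\varepsilon$. Let $x\in D_{k+1}^1\setminus\mathcal B_{k+1}$ with $|u|_x>0$. Starting at $x$, move through $D_{k+1}^1$ by the following rule.

- If the current site is further than $R_k^4$ from $\mathcal B_k^*$, use the estimate at level $k$. This is a *step*. It has length at most $L_k$, ends in $D_k^4$, and multiplies the cell norm by at least $e^{m_kL_k}$.
- Otherwise use (G2) with $t=4$. This is a *jump*. It ends in $D_{k+1}^4$ and at least doubles the cell norm.

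Stop at the first site of $D_{k+1}^4$ outside $\Lambda_{L_{k+1}-3\Delta_k}(x)$. No site is repeated, so the procedure stops. All the sets it uses lie in $\Lambda_{L_{k+1}}(x)$.

The values of $|y-x|$ traversed by jumps lie in a set of total length at most $\Delta_k$. There are therefore at least $(L_{k+1}-4\Delta_k)/L_k$ steps. We may take $m_{k+1}=m_k(1-L_k^{-1})$, and then $m_k\ge m_0/2$ for all $k$.

(c) If $x\in D_k^2$, then $\Lambda_{L_0}(x)$ is typical, is contained in $D_k^1$, and contains at most one site of $Z$. The claim follows from (4.4).

Otherwise, let $j<k$ be the largest index with $\operatorname{dist}(x,\mathcal B_j^*)\le R_j^2$. Since $x\notin\mathcal B_{j+1}$, we can use (G2) at level $j$ with $t=2$ and $y=x$. The component $\mathcal C$ avoids $Z$, so $\phi$ is a solution in it. If $|\phi|_x>0$, we obtain $y'\in D_{j+1}^1$ with $|\phi|_{y'}\ge2|\phi|_x$ and $|y'-x|\le\Delta_j$. For $j<i<k$ we have $\operatorname{dist}(y',\mathcal B_i^*)>R_i^2-\Delta_j>R_i$. Hence $y'\in D_k^1$. ∎

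Let $E$ be finite with $\partial E\cap\mathcal B_k=\emptyset$. Its *hull* $\widehat E$ is obtained by adding all components of $\mathbb Z^d\setminus D_k^4$ that meet $\partial E$. Then $\partial\widehat E\subset D_k^4$, and by (a) the set $\widehat E\cup\partial\widehat E$ lies within $L_k/2$ of $E$.

### 5.2 Layers around a defect

Fix $k$ and write
$$\ell=L_k,\qquad R=R_k,\qquad\kappa=e^{-\ell^{1/3}},\qquad b=\ell^{-d-3}.$$
Let $X$ be a deterministic set with $1\le|X|\le\ell^{d+2}$. The distance to $X$ may have local maxima, so we replace it by a function that increases along some ray from every point.

Choose $|X|+1$ equally spaced unit vectors $\xi$ in a plane, and put
$$\rho(x)=\max_\xi\ \inf_{s\ge0}\big[\operatorname{dist}(x+s\xi,X)-bs\big].$$
This function is 1-Lipschitz. With $\xi$ a maximiser at $x$, it satisfies
$$b\operatorname{dist}(x,X)\le\rho(x)\le\operatorname{dist}(x,X),\qquad\rho(x+s\xi)\ge\rho(x)+bs\quad(s\ge0).\tag{5.1}$$
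Only the first inequality needs an argument. Each vector $z-x$, $z\in X$, makes an angle less than $\pi/(|X|+1)$ with at most one of the directions. Some direction $\xi$ is therefore left over, and for it $|x+s\xi-z|\ge b(s+|x-z|)$ for all $z\in X$.

Let $X_r=\{x\in\mathbb Z^d:\rho(x)\le r\ell\}$. The *layers* are $\mathcal L_1=X_1$ and $\mathcal L_r=X_r\setminus X_{r-1}$. We use only $r\le R^5$, so that $|X_r|\le\ell^C$. Define
$$a_r(u)^2=\sum_{x\in\mathcal L_r\cap D_k^4}|u|_x^2.$$

Suppose that $r\ge2$, that $\mathcal L_r\cap\mathcal B_k=\emptyset$, and that $u$ is a solution in the layers $r-1,r,r+1$. Since $\varepsilon\ell\ge\ell^{1/2}$, Lemma 5.3(b) gives
$$a_r(u)\le\kappa\max(a_{r-1}(u),a_{r+1}(u)),\tag{5.2}$$
and the same bound holds for $|u|_x$ whenever $x\in\mathcal L_r\cap D_k^1$.

Let $\mathcal E_r$ be the event that $X_r\setminus X_1$ avoids $\mathcal B_k$, and let $\mathcal E_r^*\subset\mathcal E_r$ be the event that it avoids $\mathcal B_k^*$. On $\mathcal E_{r+1}$, consider a solution in $X_{r+1}$. By (5.2), once its amplitudes stop decreasing they are non-decreasing. Likewise, if $a_r(u)\ge a_{r+1}(u)$, then
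$$a_i(u)\le\kappa a_{i-1}(u),\qquad|u|_x\le\kappa a_{i-1}(u)\quad\text{for }x\in\mathcal L_i\cap D_k^1,\qquad2\le i\le r.\tag{5.3}$$

Let $n_r$ be the largest dimension of a space of solutions in $X_{r+1}$ on which the Hermitian form $a_r^2-a_{r+1}^2$ is positive definite. It counts the solutions that are still decaying at layer $r$.

**Proposition 5.4.** *Let $r_*=R^{1/2}$. If $\alpha=\alpha(d)$ is large enough, then*
$$\mathbb P\big(\mathcal E_{r_*+1}^*\cap\{n_{r_*}>0\}\big)\le\exp(-\ell^{d+4}).$$

*Proof.* **Step 1:** *Counting decaying solutions.* We claim that on $\mathcal E_{r+1}$, for $r\ge6$,
$$n_r\le n_{r-1}\le\dots\le n_6\le\ell^{C_d}.\tag{5.4}$$
By (5.3), a solution with $a_r>a_{r+1}$ also has $a_{r-1}>a_r$. Restriction therefore maps a positive space injectively to a positive space. This proves the monotonicity.

Now let $a_6(u)>a_7(u)$. Let $\chi=\chi_E$ be the cut-off from Lemma 4.4, with $E=\widehat X_3$. Its gradient is supported in $\mathcal L_4\cap D_k^4$, so
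$$\big\||\nabla\chi|\,u\big\|\le Ca_4(u)\le C\kappa a_1(u)\le C\kappa\|\chi u\|.$$
Thus $\chi u\ne0$, and (4.1) gives $\|\nabla(\chi u)\|\le C\|\chi u\|$. By Poincaré's inequality on small cubes, a space of such functions has dimension at most $C|X_4|\le\ell^{C_d}$.

**Step 2:** *A decaying solution produces many sensitive layers.* For $j\ge21$ write $q=q(j)=j+90\ell$. Let $\mathcal S_j$ be the event that $\mathcal E_{q+6}^*$ holds and that there exist

- a solution $u$ in $X_{q+6}$ with $a_{q+5}(u)>a_{q+6}(u)$, and
- an active site $z\in D_k^3$ in one of the layers $j-1,j,j+1$,

such that
$$a_q(u)\le\kappa^{1/2}w_z(u).\tag{5.5}$$
We claim that, on the event in the proposition, $\mathcal S_j$ occurs for at least $r_*\ell^{-C_d}$ indices $j$ with $q+6\le r_*$.

Fix a solution in $X_{r_*+1}$ with $a_{r_*}>a_{r_*+1}$, and put $\Theta=\ell^{d+5}$. We first show that
$$|u|_x\le\exp(e^\Theta)\,a_{\max(i-1,1)}\qquad\text{for every }x\in\mathcal L_i,\ i<r_*.\tag{5.6}$$
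This is clear for $x\in D_k^4$. Otherwise let $E$ be the component of $x$ in $\mathbb Z^d\setminus D_k^4$ if $i\ge3$, and let $E=\widehat X_3$ if $i\le2$. The cell norms on $\partial E$ are at most $a_{\max(i-1,1)}$. By Lemma 5.3(a) or by (5.1), each site of $E$ is joined to $\partial E$, through $E$, by a path of length at most $C\ell^{d+4}$. If the largest cell norm on $E\cup\partial E$ is attained in $E$, apply Lemma 4.3(a) along such a path from that site. This proves (5.6).

Define the decay rates
$$f_1=1,\qquad f_j=\log(a_{j-10}/a_j)\ge\ell^{1/3}\quad(j=11,21,\dots).$$
For each of these indices choose $x\in\mathcal L_j\cap D_k^4$ with $|u|_x\ge\ell^{-C}a_j$. Follow a lattice approximation of the ray (5.1) from $x$ until it enters layer $j+11$, and then move to the nearest site $y\in D_k^4$. The path has length at most $C\ell^{d+4}$, and $|u|_y\le a_{j+10}$. By (5.6), the cell norms on the path and its neighbours are at most $\exp(e^\Theta)a_{\max(j-10,1)}$. Provided $j+14\le r_*$, Lemma 4.3(a) gives
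$$f_{j+10}\le e^\Theta\big(e^\Theta+f_j+C\log\ell\big)\le e^{3\Theta}f_j.\tag{5.7}$$

Suppose next that $j\ge21$, that $q+6\le r_*$, and that $\mathcal S_j$ fails. Since $x\notin\mathcal B_0$, there is an active site $z\in\Lambda_g(x)$ with sign $-$. We have $\Lambda_{g+1}(x)\subset D_k^3$, and by (5.3) the cell norms there are at most $a_{j-10}$. Since $g=o(\log L_0)$, the two parts of Lemma 4.3 give
$$\log\frac{a_{j-10}}{w_z(u)}\le C^{g+1}(f_j+C\log\ell)\le2\ell f_j.$$
As (5.5) fails, it follows that
$$\sum_{i=1}^{9\ell}f_{j+10i}\le\log\frac{a_{j-10}}{a_q}\le2\ell f_j+\ell^{1/3}\le3\ell f_j.$$
Hence $f_{j+10i}\le f_j/3$ for some $1\le i\le9\ell$.

Start at $j=21$, where $\log f_j\le6\Theta$. If $\mathcal S_j$ occurs, move to $j+10$; then $\log f$ increases by at most $3\Theta$. Otherwise move to the index just found; then $\log f$ decreases by at least one. We can make at least $r_*/(180\ell)$ moves, and $\log f$ stays non-negative. This proves the claim.

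**Step 3:** *Comparing solutions for different signs.* Define the event that the count drops,
$$\mathcal D_j=\mathcal E_{q+6}\cap\{n_{q+5}<n_{j-8}\}.$$
Fix $j$ and a coset $J$ of $7\ell\mathbb Z^d$. Let $Z$ be the set of active sites $z\in J$, in the layers $j-1,j,j+1$, that belong to $D_k^3$ for at least one of the two signs at $z$. By locality, $Z$ does not depend on the signs on $J$.

Freeze all the randomness except the signs on $Z$, and call a choice of these signs an *assignment*. In this step and the next, suppose that $\mathcal S_j$ occurs for some assignment $\omega^0$, with its site $z$ in $J$. That site then lies in $Z$. Locality has three consequences.

- The event $\mathcal E_{q+6}$ holds for every assignment. Indeed, $\mathcal E^*_{q+6}$ holds for $\omega^0$, and a cube of radius $3\ell$ contains at most one site of $J$.
- There is an assignment for which $Z\subset D_k^3$. In Steps 3 and 4, the sets $D_k^t$ refer to this assignment.
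- In the layers $r$ with $|r-j|\ge3$, the sets $D_k^t$ and the seminorms $a_r$ are the same for all assignments. So is $n_{j-8}$.

Call a solution in $X_{q+6}$ *decaying* if $a_{q+5}\ge a_{q+6}$. Let $v$ be a decaying solution for an assignment $\omega$, and let $\omega'\notin\mathcal D_j$. Put $s=\varepsilon^{-1}\max w_z(v)$, the maximum being over the sites where $\omega$ and $\omega'$ differ.

We claim that there is a decaying solution $v'$ for $\omega'$ such that
$$m\le Cs+a_q(v),\qquad a_q(v')\le2a_q(v)+\kappa^{1/2}s,\tag{5.8}$$
where $m$ is the maximum of $|v'-v|_x$ over the sites of $D_k^1$ in the layers $j-6,\dots,q+3$.

Since $\omega'\notin\mathcal D_j$, it has a space $V'$ of solutions, of dimension $n_{j-8}$, on which $a_{q+5}^2-a_{q+6}^2$ is positive. The two equations coincide in $X_{j-7}$. By Step 1, the restriction of $V'$ to this set is a positive space of maximal dimension for $a_{j-8}^2-a_{j-7}^2$. Let $v'\in V'$ be the projection of $v$ with respect to this form, and put $\phi=v'-v$. Maximality implies $a_{j-8}(\phi)\le a_{j-7}(\phi)$, and hence $a_{j-7}(\phi)\le a_{j-5}(\phi)$.

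The function $\phi$ solves the equation for $\omega'$ with sources $\pm(T_zv,T_z\cdot)$ at the sites where the assignments differ. Consider a site at which $m$ is attained.

- If it lies in layer $j-6$, then (5.2) gives $m\le\kappa a_{j-5}(\phi)\le\kappa\ell^Cm$. Thus $m=0$.
- If it lies in layer $q+3$, then (5.3) gives $m\le\kappa(a_q(v)+a_q(v'))\le\kappa(2a_q(v)+\ell^Cm)$. Thus $m\le a_q(v)$.
- Otherwise Lemma 5.3(c) gives $m\le Cs+m/2$.

This proves the first bound in (5.8). The second follows because $a_q(\phi)\le\kappa\ell^Cm$ by (5.2).

**Step 4:** *One sign removes a decaying solution.* Let $u$ be the solution provided by $\mathcal S_j$ for $\omega^0$. Choose $z\in Z$ maximising $w_z(u)$, and normalise $w_z(u)=1$. Then $a_q(u)\le\kappa^{1/2}$.

Fix arbitrary signs on $Z\setminus\{z\}$, and let $\omega^\pm$ be the two completions. We claim that at least one of them belongs to $\mathcal D_j$. Suppose that neither does.

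Step 3, applied to $u$, gives a decaying solution $u^-$ for $\omega^-$, with $m\le C\varepsilon^{-1}$ and $a_q(u^-)\le C\varepsilon^{-1}\kappa^{1/2}$. Put $w=w_z(u^-)$.

The cube $\Lambda_{L_0}(z)$ lies in $D_k^1$, and is typical for one of the signs at $z$. In this cube, $u^--u$ solves the equation for $\omega^0$ with source either $0$ or $-(T_zu^-,T_z\cdot)$. By (4.2) and (4.4),
$$1-w\le w_z(u^--u)\le C\varepsilon^{-2}w+\tfrac12.$$
Thus $w\ge c\varepsilon^2$, and so $a_q(u^-)\le\ell^C\kappa^{1/2}w$.

Apply Step 3 again, now to $u^-$ and $\omega^+$. We obtain a decaying solution $u^+$ with $m\le C\varepsilon^{-1}w$ and $a_q(u^+)\le\ell^C\kappa^{1/2}w$. The difference $u^+-u^-$ solves the equation for $\omega^+$ with source $(T_zu^-,T_z\cdot)$. Hence (4.4) gives
$$\|T_zu^+-(1+K^+)T_zu^-\|\le\varepsilon^{-C}e^{-c/\varepsilon}w.$$
By Lemma 4.2, $|(T_zu^-,T_zu^+)|\ge cw^2$.

On the other hand, Lemma 4.4 with $E=\widehat X_{q+1}$, together with (5.3), gives
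$$|(T_zu^-,T_zu^+)|\le\ell^Ca_q(u^-)a_q(u^+)\le\ell^C\kappa w^2.$$
This is a contradiction.

We have shown that $\mathcal D_j$ holds for at least half of the assignments. Let $\mathcal F_r$ be the $\sigma$-algebra generated by the sites of $X_r$. Averaging over the frozen variables and summing over the cosets $J$, we get
$$\mathbb P(\mathcal S_j\mid\mathcal F_{j-2})\le2(7\ell)^d\,\mathbb P(\mathcal D_j\mid\mathcal F_{j-2}).\tag{5.9}$$

**Step 5:** *Conclusion.* Restrict $j$ to one residue class modulo $100\ell$, with $j\ge21$ and $q+6\le r_*$. The intervals $[j-8,q+5]$ are then disjoint. By (5.4), at most $\ell^{C_d}$ of the events $\mathcal D_j$ occur. So (5.9) gives an integer $A\le\ell^{C_d}$ such that, for every $j$,
$$\mathbb E\Big[\sum_{j'\ge j}1_{\mathcal S_{j'}}\,\Big|\,\mathcal F_{j-2}\Big]\le A.$$
Moreover, $\mathcal S_j\in\mathcal F_{q+9}\subset\mathcal F_{j'-2}$ for $j'>j$. Applying Markov's inequality after each run of $2A$ occurrences, we obtain
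$$\mathbb P\Big(\sum_j1_{\mathcal S_j}\ge2Ai\Big)\le2^{-i},\qquad i\in\mathbb N.$$
By Step 2 and a union bound over the residue classes, the probability in the proposition is at most $100\ell\cdot2^{-\lfloor r_*\ell^{-C_d}\rfloor}$. Since $r_*=\ell^{\alpha/2}$, it remains to choose $\alpha$ large. ∎

### 5.3 Proof of Theorem 5.2

Let $p_k=\mathbb P(x\in\mathcal B_k)$. Reversing a sign preserves the measure, so
$$\mathbb P(x\in\mathcal B_k^*)\le(7L_k)^dp_k.\tag{5.10}$$
Since $d\ge2$, we have $g^d\ge(\log L_0)^{4/3}$. By (4.3),
$$p_0\le CL_0^de^{-c\varepsilon^{-d}}+(1-p)^{g^d}\le L_1^{-3d}.$$
As $e^{-L_k}\le L_{k+2}^{-3d}$, it suffices to show that $p_k\le L_{k+1}^{-3d}$ implies $p_{k+1}\le e^{-\ell}$.

If (G1) fails, then $\mathcal B_k^*\cap\Lambda_{2L_{k+1}}(x)$ contains $\ell$ sites at mutual distances greater than $6\ell$. By independence, this has probability at most
$$\big((5L_{k+1})^d(7\ell)^dp_k\big)^\ell\le\tfrac12e^{-\ell}.$$

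There are at most $\exp(\ell^{d+3})$ sets $X\subset\Lambda_{2L_{k+1}}(x)$ with $1\le|X|\le\ell^{d+2}$. Outside an event of probability $\frac12e^{-\ell}$, the event in Proposition 5.4 occurs for none of them. Suppose that this is so and that (G1) holds. We verify (G2).

Given $t$, $y$ and $\mathcal C$, take $X=\mathcal C\cap\mathcal B_k^*$. Then $\mathcal C$ is the $R^{t+1}$-neighbourhood of $X$, and on it the distances to $X$ and to $\mathcal B_k^*$ agree. Put $r=R^t/\ell+2$. By (5.1), $X_{r+1}\subset\mathcal C$, so $\mathcal E_{r+1}^*$ holds. Therefore $n_{r_*}=0$.

Every solution in $\mathcal C$ thus has $a_{r_*}\le a_{r_*+1}\le\dots\le a_r$. By (5.1), $y$ lies in a layer $i$ with $r_*<i\le r-2$. Hence (5.2) gives
$$|u|_y\le\kappa a_r(u)\le\tfrac12\max\{|u|_{y'}:y'\in\mathcal L_r\cap D_k^4\}.$$
All sites of $\mathcal L_r$ are further than $R^t$ from $\mathcal B_k^*$. This proves (G2). ∎

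## 6 Localisation

### 6.1 Locality of the resolvent

Let $H_{L,x}$ be the operator in $\Lambda_L(x)$ with periodic boundary conditions, and let $G_{L,x}$ be its resolvent. Let $\chi_x$ be the characteristic function of $\Lambda_{L/8}(x)$. Put $\gamma=\frac14(6\alpha)^{-3}$.

**Proposition 6.1.** *For every integer $L\ge L_0$, every non-real $\zeta$ as in §4.1, and every $\lambda\in I_\delta$,*
$$\mathbb P\big(|\operatorname{Im}\zeta|\,\|\chi_x(G-G_{L,x})\chi_x\|>e^{-c\varepsilon L}\big)\le e^{-L^{2\gamma}},\tag{6.1}$$
$$\mathbb P\big(\lambda\in\sigma(H_{L,x})\big)\le e^{-L^{2\gamma}}.\tag{6.2}$$
*If $L<L_2$, the bound (6.2) also holds for the event $\sigma(H_{L,x})\cap I_\delta\ne\emptyset$.*

*Proof.* Take $x=0$, omit it from the notation, and write $\eta=|\operatorname{Im}\zeta|$. For $\|f\|\le1$, the function $u=(G-G_L)\chi f$ is a solution in $\Lambda_L$, of norm at most $2/\eta$.

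We also use the periodic repetition of the configuration in $\Lambda_L$. On any cube smaller than the period, it has the law of the original configuration.

Suppose first that $L<L_2$. By (4.3), with the required probability $\Lambda_L$ is typical, and so is every cube of radius $L_0$ in the periodic configuration. Lemma 4.1(b) gives (6.1). Applied at a site of maximal norm, it also shows that a periodic solution with energy in $I_\delta$ vanishes.

Now let $L_{k+1}\le L<L_{k+2}$ with $k\ge1$. Consider the event that $\mathcal B_k$ is empty for the periodic configuration, and that $\operatorname{dist}(\Lambda_L,\mathcal B_j^*)>R_j^4$ for all $j\ge k$ in the original one. By Theorem 5.2 and (5.10), its complement has probability at most
$$e^{-L_{k-1}/2}\le e^{-L^{2\gamma}}.$$
On this event, the sets $D_k^4$ for the two configurations and the set $D_\infty^4$ for the original one all agree in $\Lambda_{L/2}$.

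Let $y\in D_k^4\cap\Lambda_{L/2}$. Lemma 5.3(c), with $k=\infty$ and $Z=\{y\}$, gives $\|1_yG1_y\|\le C$. At level $k$, with $Z$ the set of periodic copies of $y$, it gives $\|1_yG_L1_y\|\le C$. Since $GG^*=\operatorname{Im}G/\operatorname{Im}\zeta$, and likewise for $G_L$, we obtain
$$|u|_y\le\|1_yG\|+\|1_yG_L\|\le C\eta^{-1/2}.$$
Iterating Lemma 5.3(b), we get $|u|_y\le Ce^{-c\varepsilon L}\eta^{-1/2}$ on $D_k^1\cap\Lambda_{L/4}$. Lemma 4.4, applied to the hull of $\Lambda_{L/8}$, then gives $\eta\|\chi u\|^2\le e^{-c\varepsilon L}\eta^{-1}$. This is (6.1).

By Lemma 4.3(a), an eigenfunction of $H_L$ with eigenvalue $\lambda$ vanishes on no cell. So if $\lambda\in\sigma(H_L)$, then
$$\min_y\|1_yG_L(\lambda+i\eta)1_y\|\to\infty\qquad\text{as }\eta\to0.$$
For each $\eta$, this minimum is at most $C$ on the event above, because $D_k^4\cap\Lambda_{L/2}\neq\emptyset$ by Lemma 5.3(a). Fatou's lemma gives (6.2). ∎

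### 6.2 Proof of Theorem 3.1

Estimate (6.1) is uniform in $\operatorname{Im}\zeta$, but we can afford it at only a limited number of points $\zeta$. We choose these points according to the distribution of the eigenvalues, however singular it is.

**Step 1:** *Separating two spectra.* Let $L\ge L_0$ and $|x-y|>2L$, so that $H_{L,x}$ and $H_{L,y}$ are independent. Put $n=\exp(L^{2\gamma}/10)$. Let $\nu$ be the expected eigenvalue counting measure of $H_{L,x}$ on $I_\delta$. Its mass is at most $CL^d$, by Korn's inequality and the min–max principle. By (6.2), each of its atoms has mass at most $n^{-2}$.

For $0\le a<a'$ define an *annulus* and its *core* by
$$A(\lambda_0;a,a')=\{\lambda:a\le|\lambda-\lambda_0|\le a'\},\qquad A^\circ=\{\lambda:4a\le|\lambda-\lambda_0|\le a'/4\}.$$
Using quantiles, divide $I$ into at most $L^Cn$ closed intervals, each of length at most $\varepsilon^3$ and of mass at most $2/n$. For each endpoint $\lambda_0$, choose at most $L^Cn^2$ radii $0=t_0<t_1<\cdots$, ending at $\varepsilon^3$, such that
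$$\nu\big(A(\lambda_0;t_i,t_{i+1})\big)\le5n^{-2}.$$
A set $A$ meets both spectra with probability at most $\nu(A)^2$. Hence, with probability at least $1-L^C/n$, none of these intervals and annuli meets both spectra.

Let $\mathcal W$ be the deterministic family consisting of these annuli and of the sets
$$A(\lambda_0+jt_i/100;\,0,\,t_i/25),\qquad j\in\mathbb Z,\quad|j|\le400,\quad i\ge1.$$
It has at most $L^Cn^3$ members, all contained in $I_\delta$. We claim that, on the event just described, each $\lambda\in I$ lies in the core of a member of $\mathcal W$ that misses at least one of the two spectra.

Let $\lambda_0$ be the nearer endpoint of an interval containing $\lambda$, and let $t_i\le|\lambda-\lambda_0|\le t_{i+1}$. If $\lambda$ lies in the core of $A(\lambda_0;t_i,t_{i+1})$, we are done. Otherwise $t/4\le|\lambda-\lambda_0|\le4t$ for some positive $t\in\{t_i,t_{i+1}\}$. Then $\lambda$ lies in the core of one of the additional sets with this $t$. That set lies within $t/20$ of $\lambda$, and hence inside the interval containing $\lambda$. This proves the claim.

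**Step 2:** *Rational majorants.* Let
$$\Phi(t)=\frac1{1+t^{2L}}=-\frac1{2L}\sum_{\xi^{2L}=-1}\frac\xi{t-\xi}.$$
For $A=A(\lambda_0;a,a')\in\mathcal W$ with non-empty core, put
$$F_A(\lambda)=\Phi\Big(\frac{\lambda-\lambda_0}{a'/2}\Big)-\Phi\Big(\frac{\lambda-\lambda_0}{2a}\Big),$$
omitting the second term if $a=0$. Then $F_A\ge0$ on $\mathbb R$, $F_A\ge\frac12$ on $A^\circ$, and $F_A\le4^{-L}$ outside $A$.

The function $F_A$ is a sum of at most $4L$ simple fractions, whose poles $\zeta$ are as in §4.1. Since $|\operatorname{Im}\xi|\ge1/L$, each residue has modulus at most $|\operatorname{Im}\zeta|$. There are at most $n^4$ poles in all. So, with probability at least $1-2n^{-6}$, the event in (6.1) occurs at none of them, for either centre.

If in addition $A$ misses $\sigma(H_{L,x})$, then
$$\|1_{A^\circ}(H)\chi_x\|^2\le2\|\chi_xF_A(H)\chi_x\|\le2\big(4^{-L}+4Le^{-c\varepsilon L}\big).$$
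The same holds for $y$. Sum over $\mathcal W$, using $\varepsilon L\ge L^{1/2}$, and combine with Step 1. With probability at least $1-e^{-L^\gamma}$, we obtain a Borel partition $I=I_x\cup I_y$ such that
$$\|1_{I_x}(H)\chi_x\|+\|1_{I_y}(H)\chi_y\|\le e^{-c\varepsilon L}.\tag{6.3}$$
For $L=L_0$, the last assertion of Proposition 6.1 gives (6.3) with $I_x=I$, whatever the distance between $x$ and $y$.

**Step 3:** *Conclusion.* Return to the original variables. Given $x,y\in\mathbb Z^d$, apply (6.3) at lattice points $x',y'$ nearest to $x/\varepsilon$ and $y/\varepsilon$, with
$$L=\max(L_0,\lfloor|x'-y'|/3\rfloor).$$
The rescaled cubes $Y_x$ and $Y_y$ lie in $\Lambda_{L/8}(x')$ and $\Lambda_{L/8}(y')$. With $r=\varepsilon^{-1}+|x-y|$, we have $\varepsilon L\ge cr$ and $L\ge r$. So, with probability at least $1-e^{-r^\gamma}$, there is a partition $I=I_x\cup I_y$ with
$$\|1_{I_x}(\mathcal A^\varepsilon)1_x\|+\|1_{I_y}(\mathcal A^\varepsilon)1_y\|\le e^{-cr}.\tag{6.4}$$
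Writing $f=f1_{I_x}+f1_{I_y}$ proves part (b).

By the Borel–Cantelli lemma, almost surely, for each $x$ the bound (6.4) holds for all but finitely many $y$. For $v\in L^2(\mathbb R^d)$, the orbit $e^{-it\mathcal A^\varepsilon}1_I(\mathcal A^\varepsilon)1_xv$ is then bounded in $H^1$ and has uniformly small $L^2$-tails. It is therefore precompact, so it lies in the pure point subspace. The vectors $1_I(\mathcal A^\varepsilon)1_xv$ span a dense subspace of the range of $1_I(\mathcal A^\varepsilon)$. Hence the spectrum in $I$ is pure point.

Finally, let $\Pi$ be an eigenprojection for an eigenvalue in $I$, and choose $x$ with $1_x\Pi\ne0$. For distant $y$, (6.4) gives
$$\min(\|1_x\Pi\|,\|1_y\Pi\|)\le e^{-c|x-y|}.$$
Thus $\|1_y\Pi\|\le e^{-c|x-y|}$ for all sufficiently distant $y$. This proves the decay of the eigenfunctions. It also shows that $\Pi$ is compact, and hence of finite rank. ∎

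## 7 Examples

In the first two examples we enlarge $I$, if necessary, so that it has positive length. Put $\varpi=\max I/\min I>1$.

### 7.1 Example 1: random scaling

This is the model of [7, §6.3]. Fix $\mathsf C_0$ and a Lipschitz domain $Q\Subset Y$ that is star-shaped with respect to a ball about the origin. Let the inclusions be $r_zQ$, with independent, identically distributed factors in a compact subset of $(0,1]$. The eigenvalues of $rQ$ are $r^{-2}$ times those of $Q$. Hence $N$ is locally constant on the support of the law.

Suppose that the support contains $r_-<r_+$ with $(r_+/r_-)^2\le\varpi$. No eigenvalue can pass from one side of $I$ to the other between these two factors, so they have the same value of $N$. Assumption 2.3(a) follows by conditioning on small neighbourhoods of $r_\pm$ and taking $K=\frac12(r_-+r_+)\overline Q$.

Theorem 3.1 therefore holds in **every gap for every scaling law with infinite support**, including purely atomic laws. It also holds for two-point laws with $(r_+/r_-)^2\le\varpi$. In the scalar case, this includes the sharp-interface version of the model of [8], with no density or thinness condition.

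### 7.2 Example 2: arbitrary shapes with random stiffness

Let the shapes have any law compatible with Assumption 2.1, and suppose that they are non-empty with positive probability. Let the tensors be $\theta_z\mathsf C_0$, where the factors $\theta_z$ lie in a compact subset of $(0,\infty)$ and are independent of the shapes.

Suppose that the support of $\theta_z$ contains two distinct points with ratio at most $\varpi$. Some fixed ball lies in $Q_z$ with positive probability. On that event, pair each shape with itself and use factors near these two points. This verifies Assumption 2.3(b).

Thus an arbitrarily small two-valued fluctuation of the stiffness suffices, whatever the geometry.

### 7.3 Example 3: a gap filled with eigenvalues

Let $\mathsf C_0$ be isotropic. Let each cell be empty, or contain a centred ball of radius $r_-$, or contain one of radius $r_+$. Each alternative has positive probability, and $0<r_-<r_+<\frac12$.

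Let $\lambda_1$ be a Dirichlet eigenvalue for the unit ball that has an eigenfunction of non-zero mean, and let $\lambda_2$ be the next distinct eigenvalue. Choose $(r_+/r_-)^2<\lambda_2/\lambda_1$.

By symmetry $\boldsymbol\beta$ is scalar, and it tends to $-\infty$ as $\lambda\downarrow\lambda_1/r_-^2$. So a gap begins at this point. The two balls have equally many eigenvalues below it, and Assumption 2.3(a) holds.

Almost surely there are arbitrarily large regions without inclusions. Weyl's criterion then gives $\sigma(\mathcal A^\varepsilon)=[0,\infty)$ for every $\varepsilon$, so the gap is completely filled. By Theorem 3.1, on each compact subinterval of the gap and for small $\varepsilon$, this spectrum is dense pure point with exponentially decaying eigenfunctions, and waves do not propagate.
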